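\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\DeclareMathOperator{\VC}{VCdim}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}

\title{A Sharp Sauer--Shelah Theorem for Families\\ without Long Inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s determined the largest family of subsets of $[n]$ that has no members $A\subseteq B$ with $|B\setminus A|\ge\ell$. We solve this problem for families of VC-dimension at most $d$. For all $d\ge\ell$ and $n\ge2d-\ell+1$, the maximum is $\binom nd+\dots+\binom n{d-\ell+1}$, and the extremal family is unique up to complementation. This proves Frankl's 1989 conjecture on chain-free families for all convex families, and in particular for all antichains. The bound follows from a weighted form of Pajor's inequality, which we deduce from a sharpening of Erd\H{o}s's theorem for families avoiding prescribed subcubes.
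\end{abstract}

\section{Introduction}

The \emph{trace} of a family $\cF\subseteq2^{[n]}$ on $X\subseteq[n]$ is $\cF|_X=\{F\cap X:F\in\cF\}$. Let $\Sh(\cF)$ be the collection of \emph{shattered} sets, that is, of sets $X$ with $\cF|_X=2^X$. The maximum size of such a set is the VC-dimension $\VC(\cF)$. By the lemma of Sauer, Shelah, and Vapnik and Chervonenkis \cite{Sauer1972,Shelah1972,VC1971}, $\VC(\cF)\le d$ implies $|\cF|\le\sum_{j\le d}\binom nj$. Pajor \cite{Pajor1985} refined this to $|\cF|\le|\Sh(\cF)|$.

It is natural to ask how these bounds improve when inclusions between members are restricted. Call $\cF$ \emph{$\ell$-narrow} if it has no members $A\subseteq B$ with $|B\setminus A|\ge\ell$. The $1$-narrow families are the antichains. In his work on the Littlewood--Offord problem, Erd\H{o}s extended Sperner's theorem as follows.

\begin{theorem}[Erd\H{o}s~\cite{Erdos1945}]\label{thm:erdos}
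The size of an $\ell$-narrow family $\cF\subseteq2^{[n]}$ is at most the sum of the $\ell$ largest binomial coefficients $\binom nj$. The same holds for every family with no chain of $\ell+1$ members.
\end{theorem}

With the convention that $\binom nj=0$ unless $0\le j\le n$, put
\[
 \sigma_\ell(n,d)=\binom nd+\binom n{d-1}+\dots+\binom n{d-\ell+1}.
\]
Frankl proposed a common generalization of Theorem~\ref{thm:erdos} and the Sauer--Shelah lemma.

\begin{conj}[Frankl~\cite{Frankl1989}]\label{conj:frankl}
Let $n\ge2d-\ell+2$. If $\cF\subseteq2^{[n]}$ has no chain of $\ell+1$ members and $\VC(\cF)\le d$, then $|\cF|\le\sigma_\ell(n,d)$.
\end{conj}

For uniform families, the bound $\binom nd$ is the theorem of Frankl and Pach \cite{FranklPach1984}. Zhao and Ge \cite{ZhaoGe2026} recently determined when it is attained. Friedl, Heged\H{u}s, and R\'onyai \cite{FHR2007} verified Conjecture~\ref{conj:frankl} for families contained in $\ell$ consecutive layers. In both settings, the family lies in the zero set of a polynomial of degree $\ell$, and no such polynomial is available in general. For arbitrary antichains, the conjecture was settled for $d\le2$ by Frankl \cite{Frankl1989}, for $d=3$ by Anstee and Sali \cite{AnsteeSali1997}, and for $n\ge d^{10}2^{5d-10}$ by Ge, Wang, Xu, and Zhang \cite{GWXZ2026}. Ge, Xu, and Zhao \cite{GeXuZhao2026} obtained the bound for antichains under the stronger hypothesis that $|A\setminus B|\le d$ for all members $A,B$.

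We prove the conjectured bound for every $\ell$-narrow family, throughout the range of the conjecture, and we find all extremal families.

\begin{theorem}\label{thm:main}
Let $1\le\ell\le d$ and $n\ge2d-\ell+1$. If $\cF\subseteq2^{[n]}$ is $\ell$-narrow and $\VC(\cF)\le d$, then $|\cF|\le\sigma_\ell(n,d)$. Equality holds if and only if
\[
 \cF=\bigcup_{j=d-\ell+1}^{d}\binom{[n]}{j}
 \qquad\text{or}\qquad
 \cF=\bigcup_{j=d-\ell+1}^{d}\binom{[n]}{n-j}.
\]
\end{theorem}

For $\ell>d$ the Sauer--Shelah bound is attained, and for $n<2d-\ell+1$ the bound of Theorem~\ref{thm:erdos} is attained. The maximum is therefore determined for all $n$, $d$, and $\ell$.

A family is \emph{convex} if it contains every set lying between two of its members. A convex family with no chain of $\ell+1$ members is $\ell$-narrow. Thus Theorem~\ref{thm:main} proves Conjecture~\ref{conj:frankl} for convex families and every $\ell$, and it proves the case $\ell=1$ in full. We do not settle the conjecture for families that are not $\ell$-narrow.

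The bound in Theorem~\ref{thm:main} comes from a weighted form of Pajor's inequality, in which no VC-dimension hypothesis is needed.

\begin{theorem}\label{thm:pajor}
Every $\ell$-narrow family $\cF\subseteq2^{[n]}$ satisfies
\[
 |\cF|\le\sum_{\substack{S\in\Sh(\cF)\\2|S|<n+\ell}}
 \left(1-\binom n{|S|-\ell}\Big/\binom n{|S|}\right).
\]
\end{theorem}

These weights are ballot probabilities. Ballot sets appear in the study of shattering in \cite{ARS2002,FHR2007}. For $\ell=1$ and odd $n$, the weighted count above was introduced in \cite{GWXZ2026}. There the inequality is proved on three points, and on average over small restrictions of an antichain of bounded VC-dimension on a large ground set.

Our proof follows the usual induction for Pajor's inequality, splitting the family along a random coordinate. The weights fail to satisfy the required recurrence at one level only, namely $(n+\ell)/2$. To repair this, we strengthen the induction hypothesis. Instead of one missing trace for each unshattered set, we allow any linearly independent system of subcubes disjoint from $\cF$. A polynomial argument shows that such a system can always be enlarged at the critical level by exactly the amount needed.

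Allowing several subcubes with the same fixed coordinates also gives an inequality of LYM type.

\begin{cor}\label{cor:lym}
Let $n\ge2d$, and let $\cF\subseteq2^{[n]}$ be an antichain with $\VC(\cF)\le d$. Then
\[
 \sum_{A\in\cF}\binom n{\min\{|A|,\,n-|A|,\,d\}}^{-1}\le1.
\]
\end{cor}

\noindent\textbf{Organization of the paper.}
Section~\ref{sec:filtration} proves the enlargement property of subcubes. Section~\ref{sec:descent} carries out the induction and deduces the upper bounds, and Section~\ref{sec:rigidity} identifies the extremal families. Section~\ref{sec:concluding} discusses what remains open.

\section{The subcube filtration}\label{sec:filtration}

We regard polynomials as real functions on $2^{[n]}=\{0,1\}^n$. The monomials $x_A=\prod_{i\in A}x_i$ form a basis of this function space. Let $P_k$ be the span of those with $|A|\le k$.

For $B\subseteq E\subseteq[n]$, the set $C=\{Y\subseteq[n]:Y\cap E=B\}$ is a \emph{subcube}. The coordinates in $E$ are \emph{fixed} in $C$, and $\codim C=|E|$. The indicator of $C$ is
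\[
 \mathbf1_C=x_B\prod_{i\in E\setminus B}(1-x_i)\in P_{|E|},
\]
and its only term of degree $|E|$ is $\pm x_E$. We call $C$ \emph{$\cF$-free} if $C\cap\cF=\varnothing$. Let $I_k(\cF)\subseteq P_k$ be the span of the indicators of all $\cF$-free subcubes of codimension at most $k$.

The following proposition is the only place where narrowness enters the proof of the upper bounds.

\begin{prop}\label{prop:growth}
Let $1\le\ell\le n$ and $n+\ell=2K$, where $K$ is an integer. If $\cF\subseteq2^{[n]}$ is $\ell$-narrow, then
\[
 \dim I_K(\cF)\ge\dim I_{K-1}(\cF)+\binom nK.
\]
\end{prop}

For the rest of this section, fix $n$, $\ell$, and $K$ as in the proposition. Then $\ell\le K\le n$ and $n-K=K-\ell$. For a real number $\rho$, put $\lambda_\rho=x_1+\dots+x_n-\rho$. For $T\in\binom{[n]}{K-\ell}$, define
\[
 y_T=\prod_{i\notin T}(1-x_i),
 \qquad
 u_T(\rho)=\sum_{S\in\binom{[n]}K}
 \left(\prod_{i=\ell}^{|S\setminus T|-1}\frac{K-i-\rho}{K-i}\right)x_S.
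\]
Thus $y_T$ is the indicator of the subcube $2^T$, which has codimension $K$. In the sum we always have $\ell\le|S\setminus T|\le K$, and $|S\setminus T|=\ell$ exactly when $T\subseteq S$. The coefficients of $u_T(\rho)$ are polynomials in $\rho$. The factor with $i=\ell$ vanishes at $\rho=K-\ell$, so
\begin{equation}\label{eq:special}
 u_T(K-\ell)=\sum_{\substack{S\in\binom{[n]}K\\T\subseteq S}}x_S.
\end{equation}

We first reduce $y_T$ modulo multiples of $\lambda_\rho$. The use of such multiples is familiar from Alon, Babai, and Suzuki \cite{ABS1991}. The coefficients below are those computed by Zhao and Ge \cite[Lemmas~2.2 and~3.2]{ZhaoGe2026} for uniform families, with a real parameter in place of the uniformity.

\begin{lemma}\label{lem:reduce}
Let $\rho$ be a non-integer. Modulo $\lambda_\rho P_{K-1}$, every element of $P_K$ is congruent to a linear combination of monomials of degree $K$, and $y_T$ is congruent to a nonzero multiple of $u_T(\rho)$.
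\end{lemma}

\begin{proof}
If $|A|=j<K$, then $\lambda_\rho x_A=\sum_{i\notin A}x_{A\cup\{i\}}-(\rho-j)x_A$. Iterating this relation gives, for $|A|=j\le K$,
\[
 x_A\equiv\binom{\rho-j}{K-j}^{-1}
 \sum_{\substack{S\in\binom{[n]}K\\A\subseteq S}}x_S.
\]
Here the generalized binomial coefficient is nonzero because $\rho$ is not an integer. This proves the first assertion.

Now expand $y_T=\sum_{A\subseteq[n]\setminus T}(-1)^{|A|}x_A$ and reduce each term. If $|S\setminus T|=q$, the resulting coefficient of $x_S$ is
\[
 a_q=\sum_{j=0}^q(-1)^j\binom qj\binom{\rho-j}{K-j}^{-1}
 =\binom\rho K^{-1}\sum_{j=0}^q(-1)^j\binom qj\frac{\binom\rho j}{\binom Kj}
 =\binom\rho K^{-1}\prod_{i=0}^{q-1}\frac{K-i-\rho}{K-i}.
\]
The last step is the Chu--Vandermonde identity ${}_2F_1(-q,-\rho;-K;1)=(\rho-K)_q/(-K)_q$, which is valid for $q\le K$. Hence $a_\ell\ne0$ and $y_T\equiv a_\ell\,u_T(\rho)$.
\end{proof}

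Call $S\in\binom{[n]}K$ \emph{high} if it is contained in no member of $\cF$. Call $T\in\binom{[n]}{K-\ell}$ \emph{low} if it contains no member of $\cF$. Let $V$ be the span of the functions $x_S$ with $S$ high and $y_T$ with $T$ low. Each of these is the indicator of an $\cF$-free subcube of codimension $K$, so $V\subseteq I_K(\cF)$.

\begin{lemma}\label{lem:span}
If $\cF$ is $\ell$-narrow, then $V+\lambda_\rho P_{K-1}=P_K$ for some non-integer $\rho$.
\end{lemma}

\begin{proof}
Let $N(\rho)$ be the matrix with columns indexed by $\binom{[n]}K$ whose rows are the coefficient vectors of $x_S$, for $S$ high, and of $u_T(\rho)$, for $T$ low. By Lemma~\ref{lem:reduce}, it is enough to find a non-integer $\rho$ for which $N(\rho)$ has full column rank. The minors of $N(\rho)$ are polynomials in $\rho$, so it suffices to show that $N(K-\ell)$ has full column rank.

Suppose $N(K-\ell)g=0$. Then $g(S)=0$ for every high $S$. By \eqref{eq:special}, every low $T$ satisfies
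\begin{equation}\label{eq:kernel}
 \sum_{\substack{S\in\binom{[n]}K\\T\subseteq S}}g(S)=0.
\end{equation}
Suppose $T$ is not low, so that $A\subseteq T$ for some $A\in\cF$. If a $K$-set $S\supseteq T$ were contained in some $B\in\cF$, then $A\subseteq B$ and $|B\setminus A|\ge|S\setminus T|=\ell$, contrary to narrowness. Hence every $K$-set containing $T$ is high, and \eqref{eq:kernel} holds for this $T$ as well.

Thus \eqref{eq:kernel} holds for all $T\in\binom{[n]}{n-K}$. By a theorem of Gottlieb \cite{Gottlieb1966}, for $n/2\le K\le n$ the inclusion matrix between $\binom{[n]}{n-K}$ and $\binom{[n]}K$ is nonsingular over $\mathbb R$. Therefore $g=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Take $\rho$ from Lemma~\ref{lem:span}. The function $\lambda_\rho$ has no zero on $\{0,1\}^n$, so multiplication by it is injective. Hence $\lambda_\rho P_{K-1}$ has codimension $\binom nK$ in $P_K$, and it has a complement $V'\subseteq V$ of dimension $\binom nK$.

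For a subcube $C$, the product $x_i\mathbf1_C$ is zero, or $\mathbf1_C$, or the indicator of a half of $C$. It follows that
\[
 \lambda_\rho I_{K-1}(\cF)\subseteq I_K(\cF)\cap\lambda_\rho P_{K-1}.
\]
So $I_K(\cF)$ contains the direct sum $\lambda_\rho I_{K-1}(\cF)\oplus V'$, whose dimension is $\dim I_{K-1}(\cF)+\binom nK$.
\end{proof}

\section{Descent and the weighted inequality}\label{sec:descent}

The classification of extremal families will require a bound on traces as well as on $|\cF|$, so we prove the two together. Fix integers $\ell\ge1$ and $c\ge0$. For $n\ge c$ and $\cF\subseteq2^{[n]}$, let $\tr_c(\cF)$ be the average size of $\cF|_X$ over all $X\in\binom{[n]}{n-c}$. In particular, $\tr_0(\cF)=|\cF|$. For every integer $k$, put
\[
 b_n(k)=\max\left\{0,\ \binom{n-c}k-\binom{n-c}{k-\ell-c}\right\},
 \qquad M_n=\sum_kb_n(k).
\]
For $0\le k\le n$, put $w_n(k)=b_n(k)/\binom nk$. By the symmetry and unimodality of binomial coefficients, the difference in the definition of $b_n(k)$ is nonnegative when $2k\le n+\ell$ and nonpositive when $2k\ge n+\ell$.

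An \emph{independent system} for $\cF$ is a collection of $\cF$-free subcubes whose indicators are linearly independent.

\begin{theorem}\label{thm:cubes}
Let $n\ge c$, let $\cF\subseteq2^{[n]}$ be $\ell$-narrow, and let $\cC$ be an independent system for $\cF$. Then
\[
 \delta(\cF,\cC):=M_n-\tr_c(\cF)-\sum_{C\in\cC}w_n(\codim C)\ge0.
\]
\end{theorem}

For $c=0$ and $\cC=\varnothing$, this is the first assertion of Theorem~\ref{thm:erdos}.

We begin with the recurrence for the weights. For $n>c$ and $0\le k\le n$, define
\[
 \overline w_n(k)=\frac kn\,w_{n-1}(k-1)+\frac{n-k}n\,w_{n-1}(k)
 =\frac{b_{n-1}(k-1)+b_{n-1}(k)}{\binom nk},
\]
where a term with coefficient zero is omitted.

\begin{lemma}\label{lem:weights}
Let $n>c$. Then $\overline w_n(k)=w_n(k)$ whenever $2k\ne n+\ell$. Moreover, $\sum_{k=0}^n\binom nk\overline w_n(k)=2M_{n-1}$.
\end{lemma}

\begin{proof}
If $2k\le n+\ell-1$, the differences defining $b_n(k)$, $b_{n-1}(k)$, and $b_{n-1}(k-1)$ are all nonnegative, and Pascal's rule gives $b_n(k)=b_{n-1}(k-1)+b_{n-1}(k)$. If $2k\ge n+\ell+1$, all three numbers are zero. The second assertion follows by summing the definition of $\overline w_n$.
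\end{proof}

Proposition~\ref{prop:growth} lets us compensate for the exceptional level.

\begin{lemma}\label{lem:enlarge}
Let $n>c$, let $\cF\subseteq2^{[n]}$ be $\ell$-narrow, and let $\cC$ be an independent system for $\cF$. Then there is an independent system $\cC'$ for $\cF$ such that
\[
 \delta(\cF,\cC)=2M_{n-1}-\tr_c(\cF)-\sum_{C\in\cC'}\overline w_n(\codim C).
\]
\end{lemma}

\begin{proof}
If $n+\ell$ is odd or $\ell>n$, then Lemma~\ref{lem:weights} gives $\overline w_n=w_n$ and $2M_{n-1}=M_n$. In this case take $\cC'=\cC$.

Otherwise $n+\ell=2K$ with $K\le n$. Put $e=\binom nK\overline w_n(K)$. Since $w_n(K)=0$, Lemma~\ref{lem:weights} gives $2M_{n-1}=M_n+e$. Delete from $\cC$ all subcubes of codimension at least $K$; they have $w_n$-weight zero. The remaining indicators lie in $I_{K-1}(\cF)$. By Proposition~\ref{prop:growth}, there are $\binom nK$ subcubes of codimension exactly $K$ that are $\cF$-free and whose indicators are independent modulo $I_{K-1}(\cF)$. Adding them produces an independent system $\cC'$ with
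\[
 \sum_{C\in\cC'}\overline w_n(\codim C)=\sum_{C\in\cC}w_n(\codim C)+e.
\]
The two occurrences of $e$ cancel, which proves the identity.
\end{proof}

For $i\in[n]$, the two \emph{sections} of $\cF$ are the following families on $[n]\setminus\{i\}$:
\[
 \cF_i^0=\{A\in\cF:i\notin A\},\qquad
 \cF_i^1=\{A\setminus\{i\}:i\in A\in\cF\}.
\]
Sections of an $\ell$-narrow family are $\ell$-narrow.

\begin{prop}\label{prop:descent}
Under the hypotheses of Lemma~\ref{lem:enlarge}, there are independent systems $\cC_i^\varepsilon$ for the sections $\cF_i^\varepsilon$ such that
\[
 \delta(\cF,\cC)=\frac1n\sum_{i=1}^n
 \bigl(\delta(\cF_i^0,\cC_i^0)+\delta(\cF_i^1,\cC_i^1)\bigr).
\]
\end{prop}

\begin{proof}
Take $\cC'$ from Lemma~\ref{lem:enlarge}, and fix $i$. If $i$ is not fixed in $C\in\cC'$, then $\mathbf1_C=(1-x_i)\mathbf1_C+x_i\mathbf1_C$. Since $\mathbf1_C$ lies outside the span of the other indicators, so does one of these two summands. We may therefore replace $C$ by one of its halves and retain an independent system. We do this for the subcubes one at a time, until $i$ is fixed in all of them.

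Now sort the subcubes by the value $\varepsilon$ of $x_i$, and delete the coordinate $i$. This gives independent systems $\cC_i^\varepsilon$ for $\cF_i^\varepsilon$. Each $C\in\cC'$ of codimension $k$ yields exactly one subcube. Its codimension is $k-1$ if $i$ is fixed in $C$, and $k$ otherwise. Averaged over $i$, its $w_{n-1}$-weight is thus $\overline w_n(k)$.

Finally, whenever $i\in X$, the size of $\cF|_X$ is the sum of the sizes of the traces of $\cF_i^0$ and $\cF_i^1$ on $X\setminus\{i\}$. Averaging over all pairs $i\in X$ with $|X|=n-c$ gives
\[
 \tr_c(\cF)=\frac1n\sum_{i=1}^n\bigl(\tr_c(\cF_i^0)+\tr_c(\cF_i^1)\bigr).
\]
The required identity now follows from Lemma~\ref{lem:enlarge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubes}]
By Proposition~\ref{prop:descent} and induction on $n$, it is enough to treat $n=c$. In that case $M_c=w_c(0)=1$, and all other weights vanish. The only subcube of codimension zero is the whole cube. If $\cF\ne\varnothing$, then $\tr_c(\cF)=1$ and the whole cube is not $\cF$-free. If $\cF=\varnothing$, then $\tr_c(\cF)=0$ and $\cC$ has weight at most one. In both cases $\delta(\cF,\cC)\ge0$.
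\end{proof}

\begin{cor}\label{cor:traces}
Let $n\ge c$, and let $\cF\subseteq2^{[n]}$ be $\ell$-narrow. Then
\[
 \tr_c(\cF)\le\sum_{S\in\Sh(\cF)}w_n(|S|).
\]
If also $\VC(\cF)\le d$ and $2d\le n+\ell$, then $\tr_c(\cF)\le\sigma_{\ell+c}(n-c,d)$.
\end{cor}

\begin{proof}
For each $E\notin\Sh(\cF)$, a missing trace on $E$ defines an $\cF$-free subcube $C_E$ whose set of fixed coordinates is $E$. The indicator of $C_E$ is $\pm x_E$ plus terms of smaller degree, so these subcubes form an independent system $\cC$. Since $M_n=\sum_{S\subseteq[n]}w_n(|S|)$, we have
\begin{equation}\label{eq:shattered}
 \delta(\cF,\cC)=\sum_{S\in\Sh(\cF)}w_n(|S|)-\tr_c(\cF).
\end{equation}
Theorem~\ref{thm:cubes} gives the first assertion. Under the additional hypotheses, the sum in \eqref{eq:shattered} is at most $\sum_{k\le d}b_n(k)$, which telescopes to $\sigma_{\ell+c}(n-c,d)$.
\end{proof}

Taking $c=0$ proves Theorem~\ref{thm:pajor} and the inequality in Theorem~\ref{thm:main}.

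\begin{proof}[Proof of Corollary~\ref{cor:lym}]
Take $\ell=1$ and $c=0$, and consider the following subcubes:
\begin{enumerate}[(i)]
\item one $\cF$-free subcube $C_E$, as above, for each $E$ with $|E|>d$;
\item $\{Y:Y\supseteq T\}$, for each $T$ with $|T|\le d$ that properly contains a member of $\cF$;
\item $\{Y:Y\subseteq T\}$, for each $T$ with $|T|\ge n-d$ that is properly contained in a member of $\cF$.
\end{enumerate}
Because $\cF$ is an antichain, all of them are $\cF$-free, and no subcube in (ii) meets a subcube in (iii). The indicators within (ii) are independent, as are those within (iii). By disjointness of supports they are jointly independent, and they lie in $P_d$. The indicators in (i) are independent modulo $P_d$. So the three types together form an independent system.

Type (i) has total weight $M_n-\binom nd$. A uniformly random maximal chain contains at most one member of $\cF$. Hence the proportion of $k$-sets that properly contain a member is at least $\sum_{A\in\cF,\,|A|<k}\binom n{|A|}^{-1}$. The total weight of type (ii) is therefore at least
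\[
 \sum_{\substack{A\in\cF\\|A|<d}}\binom n{|A|}^{-1}\sum_{k=|A|+1}^db_n(k)
 =\sum_{\substack{A\in\cF\\|A|<d}}\left(\binom nd\binom n{|A|}^{-1}-1\right).
\]
The same estimate holds for type (iii), with the sum taken over members of size greater than $n-d$. Since $n\ge2d$, no member occurs in both sums. Substituting these weights into Theorem~\ref{thm:cubes} and dividing by $\binom nd$ gives the result.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

We first classify the extremal antichains, and then pass to larger $\ell$ using the case $c=1$ of Corollary~\ref{cor:traces}. Until the proof of Theorem~\ref{thm:main}, take $\ell=1$ and $c=0$. Then
\[
 w_n(k)=\max\left\{0,\ 1-\frac k{n-k+1}\right\},
\]
which is nonincreasing in $k$.

Call an antichain $\cF$ \emph{tight} if $\delta(\cF,\cC)=0$ for some independent system $\cC$. By Proposition~\ref{prop:descent} and Theorem~\ref{thm:cubes}, every section of a tight antichain is tight. Consequently, its intersection with any subcube is tight when viewed as a family on the unfixed coordinates.

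\begin{lemma}\label{lem:nottight}
The following antichains are not tight:
\begin{enumerate}[(i)]
\item $\{A,[p]\setminus A\}$ on the ground set $[p]$, where $p\ge3$ and $\varnothing\ne A\subsetneq[p]$;
\item $\{\{1\},\{2\}\}$ and $\{\{1,3\},\{2,3\}\}$ on the ground set $[3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $\cC$ be an independent system, and let $m_k$ count its subcubes of codimension at most $k$. Every subcube of codimension at most one meets the family, so $m_0=m_1=0$. For $k\ge2$, evaluation at the two members imposes two independent conditions on $P_k$, so $m_k\le\dim P_k-2$. Setting $w_p(p+1)=0$ and summing by parts, we obtain
\[
\begin{aligned}
 M_p-\sum_{C\in\cC}w_p(\codim C)
 &=\sum_{k=0}^p\bigl(w_p(k)-w_p(k+1)\bigr)(\dim P_k-m_k)\\
 &\ge\bigl(1-w_p(1)\bigr)+(p+1)\bigl(w_p(1)-w_p(2)\bigr)+2w_p(2).
\end{aligned}
\]
Since $w_p(1)=(p-1)/p$ and $w_p(2)=(p-3)/(p-1)$, the last expression equals $3$. Thus $\delta\ge1$.

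For (ii), we have $M_3=3$, $w_3(1)=2/3$, and $w_3(2)=w_3(3)=0$. Each of the two families avoids exactly one subcube of codimension one. Thus $\delta\ge1/3$.
\end{proof}

\begin{prop}\label{prop:tight}
A tight antichain with at least two members is a complete layer.
\end{prop}

\begin{proof}
Choose distinct members $A,B$ for which $p=|A\triangle B|$ is minimal. Then $p\ge2$. The smallest subcube containing $A$ and $B$ has dimension $p$, and by minimality it contains no other member. Lemma~\ref{lem:nottight}(i) forces $p=2$. Hence $B=(A\setminus\{a\})\cup\{b\}$ for some $a\in A$ and $b\notin A$. We call two sets related in this way \emph{neighbors}.

We claim that every neighbor of $A$ belongs to $\cF$. Let $b'\notin A\cup\{b\}$, and consider the subcube through $A$ whose unfixed coordinates are $a,b,b'$. In it, $A$ and $B$ appear as $\{a\}$ and $\{b\}$, and the only set incomparable with both is $\{b'\}$. By Lemma~\ref{lem:nottight}(ii), this set must also occur. So $(A\setminus\{a\})\cup\{b'\}\in\cF$ for every $b'\notin A$.

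Now take any $b'\notin A$ and $a'\in A\setminus\{a\}$. In the subcube through $A$ whose unfixed coordinates are $a,a',b'$, we have found the members $\{a,a'\}$ and $\{a',b'\}$. As before, Lemma~\ref{lem:nottight}(ii) forces the member $\{a,b'\}$. That is, $(A\setminus\{a'\})\cup\{b'\}\in\cF$, which proves the claim.

The claim applies to every member that has a neighbor in $\cF$. Any two sets of size $|A|$ are joined by a sequence of neighbors, so $\cF$ contains the whole layer of $A$. Being an antichain, it contains nothing else.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality was proved in Corollary~\ref{cor:traces}. The two displayed families are $\ell$-narrow, have VC-dimension at most $d$, and have $\sigma_\ell(n,d)$ members. Suppose now that $|\cF|=\sigma_\ell(n,d)$. We use induction on $\ell$.

If $\ell=1$, then \eqref{eq:shattered} shows that $\cF$ is tight. It has $\binom nd\ge2$ members, so it is a complete layer by Proposition~\ref{prop:tight}. The only layers of this size are $\binom{[n]}d$ and $\binom{[n]}{n-d}$.

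Let $\ell\ge2$, and put $\cD_i=\cF_i^0\cap\cF_i^1$. If $A\subseteq B$ are members of $\cD_i$, then $A$ and $B\cup\{i\}$ are members of $\cF$. Hence $\cD_i$ is $(\ell-1)$-narrow. If $\cD_i$ shatters $S$, then $\cF$ shatters $S\cup\{i\}$. Hence $\VC(\cD_i)\le d-1$. The parameters $(n-1,d-1,\ell-1)$ satisfy the hypotheses of the theorem, so $|\cD_i|\le\sigma_{\ell-1}(n-1,d-1)$.

On the other hand, the trace of $\cF$ on $[n]\setminus\{i\}$ has $|\cF|-|\cD_i|$ members. Corollary~\ref{cor:traces} with $c=1$, together with Pascal's rule, gives
\[
 \frac1n\sum_{i=1}^n|\cD_i|=|\cF|-\tr_1(\cF)
 \ge\sigma_\ell(n,d)-\sigma_{\ell+1}(n-1,d)=\sigma_{\ell-1}(n-1,d-1).
\]
Therefore every $\cD_i$ is extremal. By induction, $\cD_i$ consists of all subsets of $[n]\setminus\{i\}$ whose sizes lie in an interval $J_i$, where $J_i$ is one of
\[
 J^-=[d-\ell+1,\ d-1],\qquad J^+=[n-d,\ n-d+\ell-2].
\]

Suppose that the intervals $J_i$ are not all equal. Then $J^-\ne J^+$, so $n\ge2d-\ell+2$. Take $i,j$ with $J_i=J^-$ and $J_j=J^+$. Choose $A\subseteq[n]\setminus\{i\}$ of size $d-\ell+1$, and choose $B\supseteq A\cup\{j\}$ of size $n-d+\ell-1$. Then $A\in\cD_i$ and $B\setminus\{j\}\in\cD_j$, so $A,B\in\cF$. But $|B\setminus A|=n-2d+2\ell-2\ge\ell$, contrary to narrowness.

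So all the intervals agree. After complementing the members of $\cF$ if necessary, we may assume that they equal $J^-$. Every set whose size lies in $J^-$ omits some $i$, and hence belongs to $\cF$. Every $d$-set has the form $A\cup\{i\}$ with $A\in\cD_i$, and hence belongs to $\cF$. Thus $\cF$ contains the layers $d-\ell+1,\dots,d$, and these account for all its members.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

For $\ell\ge2$, our argument does not cover families that have no long chain but do have long inclusions. The obstacle is Proposition~\ref{prop:growth}. For $a\ge2$, the family $\binom{[2a]}{a-1}\cup\binom{[2a]}{a+1}$ has no chain of three members, yet it meets every subcube of codimension at most $a+1$.

Theorem~\ref{thm:main} does give Conjecture~\ref{conj:frankl} asymptotically near $n=2d$. A family with no chain of $\ell+1$ members is a union of $\ell$ antichains. So if its VC-dimension is at most $d$ and $n\ge2d$, it has at most $\ell\binom nd$ members. This is $(1+o(1))\sigma_\ell(n,d)$ whenever $\ell(n-2d+\ell)=o(n)$.

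Write $\partial_j\cF$ for the family of $j$-sets contained in members of $\cF$. Zhao and Ge \cite[Conjecture~4.1]{ZhaoGe2026} conjectured that $|\cF|\le|\partial_d\cF|$ for every antichain with $\VC(\cF)\le d$ whose members have more than $d$ elements. Every shattered set lies in a member, so for $n\ge2d$ Theorem~\ref{thm:pajor} gives
\[
 |\cF|\le|\partial_d\cF|+\sum_{j=0}^{d-1}
 \left(|\partial_j\cF|-\frac{j+1}{n-j}\,|\partial_{j+1}\cF|\right).
\]
Each summand is the slack in the local LYM inequality between two consecutive shadows. Removing these terms would prove their inequality. This appears to require a version of Theorem~\ref{thm:cubes} in which the coordinates are not weighted equally.

\end{document}
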